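\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\Dr}{Dr}
\DeclareMathOperator{\TGr}{TGr}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
{\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
}
\numberwithin{equation}{section}

\begin{document}

\title{On morphisms of configuration spaces and Dressians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all morphisms between moduli spaces of ordered points in linear general position, for arbitrary dimensions and numbers of points and over every algebraically closed field. In characteristic different from $2$, the non-constant ones are compositions of forgetful maps, projections, Gale duality, Veronese maps and Frobenius maps. In characteristic $2$ there are two further constructions. Over the complex numbers the classification covers all holomorphic maps.

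We deduce this from a classification of the linear maps between Dressians. It also determines the linear automorphisms of all Dressians and tropical Grassmannians.
\end{abstract}

\maketitle
\centerline{MSC(2020): 14N20, 14T15, 14M15, 05B35, 32H02}

\section{Introduction}

Given $n$ points in linear general position in $\PP^{k-1}$, in which ways can one construct from them $m$ points in linear general position in $\PP^{l-1}$? The construction should be algebraic, respect projective equivalence, and work for every configuration. Thus we are asking for the morphisms
$$X(k,n)\longrightarrow X(l,m),$$
where $X(k,n)$ is the moduli space of $n$ ordered points in linear general position in $\PP^{k-1}$. Throughout we assume $2\le k\le n-2$ and $2\le l\le m-2$, so that both spaces have positive dimension.

For points on a line, where $X(2,n)=M_{0,n}$, the problem goes back to Kaliman and Lin, see \cite{Lin}. It has been taken up again by Chen and Salter \cite{CS}, and it belongs to the rigidity questions for algebro-geometric constructions surveyed by Farb \cite{Farb}. In higher dimension the closest result known to us is due to Feler \cite{Feler}. He determined the holomorphic functions on these configuration spaces which omit two values. From this he deduced, for $n\neq 2k$, a description of the holomorphic self-maps which are equivariant for the symmetric group $S_n$, up to an automorphism of $S_n$. Here we solve the problem for all $(k,n)$ and $(l,m)$, in every characteristic and without an equivariance assumption.

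There are three classical constructions. A \emph{minor map} projects from some of the points, forgets some others and relabels the rest. \emph{Gale duality} is an isomorphism $X(k,n)\to X(n-k,n)$. The \emph{Veronese map} $X(2,n)\to X(l,n)$ places the points on a rational normal curve. In characteristic $2$ we need two more. The \emph{nucleus map} $X(2,n)\to X(3,n+1)$ places the points on a conic and adds the common point of its tangents. The \emph{diagonal map} $X(2,5)\to X(3,6)$ regards three of five collinear points as the diagonal points of a quadrangle and replaces them by its four vertices.

\begin{thmintro}[{\bf \ref{thm:morphisms}}]
Over an algebraically closed field of characteristic $p\ge 0$, every non-constant morphism $X(k,n)\to X(l,m)$ is a composition of minor maps, Gale dualities and Veronese maps, of Frobenius maps if $p>0$, and of nucleus maps and diagonal maps if $p=2$.
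\end{thmintro}

Over $\C$ the same list describes all non-constant holomorphic maps, see Corollary \ref{cor:holomorphic}. In particular, for $p\ne2$ no non-constant morphism increases the number of points. The restriction on the characteristic is already needed in the smallest case.

\begin{example}
In characteristic $2$, the points $0,1,\infty,t,t^2$ of $\PP^1$ are distinct whenever the first four are. This defines a section of the forgetful map $M_{0,5}\to M_{0,4}$.
\end{example}

We prove Theorem \ref{thm:morphisms} by tropicalizing. A morphism of very affine varieties induces a linear map between their tropicalizations. For arrangement complements and Bergman fans this is used by Kurul and Werner \cite{KW} and by Shaw and Werner \cite{SW}. The tropicalization of $X(k,n)$ is the tropical Grassmannian \cite{SS}. It lies in the Dressian $\Dr(k,n)$, the space of valuations of the uniform matroid \cite{DW}, \cite{HJJS}. Both sit in a real vector space $V(k,n)$, see Section \ref{sec:dressians}. The five constructions above induce linear maps between these spaces, which we write down in Section \ref{sec:examples}.

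\begin{thmintro}[{\bf \ref{thm:linear}}]
For a non-zero linear map $T\colon V(k,n)\to V(l,m)$ the following are equivalent:
\begin{enumerate}
\item $T$ maps $\Dr(k,n)$ into $\Dr(l,m)$.
\item $T$ maps the tropical Grassmannian, in some characteristic, into $\Dr(l,m)$.
\item $T$ is a positive multiple of a composition of minor maps, dualities, Veronese maps, nucleus maps and diagonal maps.
\end{enumerate}
\end{thmintro}

The full statement gives a normal form for $T$. Abreu and Pacini \cite{AP} showed that for $n\ge5$ the automorphism group of the cone complex $\Dr(2,n)=M_{0,n}^{\mathrm{trop}}$ is $S_n$. For linear automorphisms we obtain the corresponding result in every rank.

\begin{corintro}[{\bf \ref{cor:aut}}]
Every linear automorphism of a Dressian or of a tropical Grassmannian is a positive multiple of a permutation of the ground set, possibly composed with duality if $n=2k$.
\end{corintro}

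The proof needs no information about the maximal cones of these fans. It only uses the valuations which come from matroids with one or two non-bases. In Section \ref{sec:octahedra} we use them to classify the linear maps to $\Dr(2,4)$ and $\Dr(2,5)$. As in the work of Lin and Feler, a general map is then studied through its effect on cross ratios. There are two kinds of maps to $\Dr(2,5)$, which we call regular and special. Section \ref{sec:regular} treats maps whose five-element minors are all regular. In Section \ref{sec:rank3} we show that special minors lead to the two constructions from characteristic $2$. We return to varieties in Section \ref{sec:morphisms}.

Our arguments rely on linearity. They leave open whether, for $k\ge3$, every automorphism of $\Dr(k,n)$ as an abstract cone complex comes from a linear one.

\section{Configurations and Dressians}\label{sec:dressians}

Let $K$ be an algebraically closed field. We label points by a finite set $E$ of size $n$, and write $X(k,E)$ for $X(k,n)$. Its points are represented by $k\times E$ matrices whose maximal minors $p_B$ are all non-zero, up to row operations and scaling of columns.

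Let $e_B$, for $k$-subsets $B\subset E$, be the standard basis of $\R^{\binom Ek}$. Let $V(k,E)$ be the quotient of this space by the span of the vectors $\sum_{B\ni i}e_B$, for $i\in E$. Thus we identify two vectors $w$ if they differ by a function of the form $B\mapsto\sum_{i\in B}c_i$. Two $k$-subsets are \emph{adjacent} if they share $k-1$ elements, and \emph{distant} if they share fewer. We abbreviate $S\cup\{a,b\}$ to $Sab$.

An \emph{octahedron} is a pair $O=(S,Q)$ of disjoint subsets of $E$ with $|S|=k-2$ and $|Q|=4$. We call $Q$ its \emph{quartet}. Its six \emph{vertices} are the sets $Sab$ with $a,b\in Q$ distinct. They form three antipodal pairs, one for each \emph{pairing} $ab|cd$ of $Q$. If two distant sets are adjacent to a common set, then they are antipodal in a unique octahedron, and the sets adjacent to both are its other four vertices. In particular, two distinct octahedra share no antipodal pair, and so they share at most three vertices.

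Each octahedron defines a linear map
$$\rho_O\colon V(k,E)\to\R^3/\R(1,1,1),\qquad w\mapsto\sum_{ab|cd}(w_{Sab}+w_{Scd})\,e_{ab|cd},$$
where the basis of $\R^3$ is indexed by the pairings of $Q$. Let $\Lambda$ be the union of the three rays spanned by the vectors $e_{ab|cd}$. The \emph{Dressian} is
$$\Dr(k,E)=\{w\in V(k,E)\mid \rho_O(w)\in\Lambda\text{ for all }O\}.$$

A point of $X(k,E)$ over a valued extension of the trivially valued field $K$ gives a vector $(\val p_B)_B\in V(k,E)$. The closure of the set of all these vectors is the \emph{tropical Grassmannian} $\TGr_K(k,E)$. With suitable signs, the three-term Pl\"ucker relation for $O$ reads
\begin{equation}\label{eq:cross}
x=\pm\frac{p_{Sab}\,p_{Scd}}{p_{Sac}\,p_{Sbd}},\qquad 1-x=\pm\frac{p_{Sad}\,p_{Sbc}}{p_{Sac}\,p_{Sbd}}.
\end{equation}
Hence $\TGr_K(k,E)\subset\Dr(k,E)$. We call $x$ a \emph{cross ratio} of $O$. There is one for each ordering of the three pairings.

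\begin{lemma}\label{lem:injective}
If $\rho_O(w)=0$ for all $O$, then $w=0$ in $V(k,E)$. Moreover, $X(k,E)$ is an open subset of an affine space whose coordinates are cross ratios.
\end{lemma}

\begin{proof}
The hypothesis says that $w_{R\cup a}-w_{R\cup b}$ is unchanged when one element of the $(k-1)$-set $R\subset E\setminus\{a,b\}$ is exchanged. So this difference is a number $d_{ab}$ independent of $R$. Since $n\ge k+2$, we can choose $R$ avoiding three given elements, which gives $d_{ab}+d_{bc}=d_{ac}$. Therefore $d_{ab}=c_a-c_b$ for some $c\in\R^E$, and $w_B-\sum_{i\in B}c_i$ is constant. This proves the first claim.

Every configuration has a unique representative $(I\,|\,A)$ in which the first row and column of $A$ consist of ones. The other entries $a_{ij}=a_{11}a_{ij}/(a_{1j}a_{i1})$ are cross ratios.
\end{proof}

\begin{lemma}\label{lem:test}
For every $K$, the set $\TGr_K(k,E)$ contains all vectors $e_B$, and all vectors $e_B+e_{B'}$ with $B,B'$ distant.
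\end{lemma}

\begin{proof}
Choose $b\in B\setminus B'$ and $b'\in B'\setminus B$, and take general vectors $v_i\in K^k$ for $i\ne b,b'$. The sets $B\setminus b$ and $B'\setminus b'$ are different, so they span different hyperplanes $H$ and $H'$. Choose $v_b\in H$ and $v_{b'}\in H'$ general.

We claim that $B$ and $B'$ are the only dependent $k$-sets. This is clear for sets containing at most one of $b,b'$. For a set $Sbb'$, consider the images of $H$ and $H'$ in the two-dimensional quotient by the span of $S$. They are non-zero, and they cannot be the same line because $H\neq H'$. Hence $Sbb'$ is independent.

Now work over $K((t))$ and replace $v_b,v_{b'}$ by $v_b+tu$ and $v_{b'}+tu'$, where $u\notin H$ and $u'\notin H'$. The minors then have valuation vector $e_B+e_{B'}$. For $e_B$ we use the same construction with $b$ alone.
\end{proof}

\begin{definition}
A linear map $T\colon V(k,E)\to V(l,F)$ is admissible if it sends all the vectors listed in Lemma \ref{lem:test} into $\Dr(l,F)$.
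\end{definition}

Finally we recall that $\Dr(2,F)$ is the space of trees with leaf set $F$, see \cite{SS}. Each of its points is uniquely a positive combination of pairwise compatible splits $A|A'$ of $F$ with $|A|,|A'|\ge2$, where the split stands for the vector $\sum_{\{i,j\}\subset A}e_{ij}$. The splits are the internal edges of the tree and the coefficients are their lengths. The maps $\rho_O$ restrict the tree to four leaves.

\section{The five constructions}\label{sec:examples}

The maximal minors of a generic matrix are distinct irreducible polynomials. Hence the units on $X(k,E)$ are the constant multiples of the monomials $\prod p_B^{a_B}$ with $\sum_{B\ni i}a_B=0$ for all $i$. Their exponent vectors form a full lattice in the dual of $V(k,E)$. A morphism $\phi\colon X(k,E)\to X(l,F)$ pulls back units to units, so it induces a linear map
$$\trop(\phi)\colon V(k,E)\to V(l,F).$$
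This map sends the valuation vector of a point to that of its image. By Lemma \ref{lem:test} it is admissible.

We now list the morphisms we need, together with their linear maps.

\smallskip
i) Let $C\subset E$ have size $k-l$ and let $\iota\colon F\to E\setminus C$ be injective. The \emph{minor map} projects from the points in $C$ and keeps the points in $\iota(F)$. Its linear map is $T(w)_J=w_{C\cup\iota(J)}$.

\smallskip
ii) \emph{Duality} replaces the row space of a matrix by its orthogonal complement. Its linear map is $T(w)_J=w_{E\setminus J}$. A minor map followed by duality is a \emph{dual minor map}. It has the form $T(w)_J=w_{C\cup\iota(F\setminus J)}$. In both cases we call $\iota$ the \emph{labeling} of the map. Minor maps and dual minor maps send Dressians into Dressians.

\smallskip
iii) The \emph{Veronese map} $X(2,F)\to X(l,F)$ replaces each column $(x,y)$ by $(x^{l-1},x^{l-2}y,\dots,y^{l-1})$. The Vandermonde determinant gives
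$$\ver_l(u)_J=\sum_{\{i,j\}\subset J}u_{ij}.$$
This is the weighted dissimilarity map studied in \cite{CGMS}. It satisfies $\rho_{(S,Q)}\circ\ver_l=\rho_{(\emptyset,Q)}$.

\smallskip
iv) In characteristic $2$, the \emph{nucleus map} $X(2,E)\to X(3,E\cup\infty)$ replaces each column $(x,y)$ by $(x^2,xy,y^2)$ and adds the column $(0,1,0)$. The new minors are $p_{ij}p_{ih}p_{jh}$ and $p_{ij}^2$. Hence
$$\nu(u)_{ijh}=u_{ij}+u_{ih}+u_{jh},\qquad \nu(u)_{ij\infty}=2u_{ij}.$$

\smallskip
v) Let $G=\{0,a,b,c\}$ be the Klein four-group. In characteristic $2$ we define the \emph{diagonal map} $X(2,\{1,2,a,b,c\})\to X(3,\{1,2\}\cup G)$ as follows. Given columns $v_1,v_2,v_a,v_b,v_c$, put
$$z_0=0,\qquad z_a=p_{bc}v_a,\qquad z_b=p_{ac}v_b,\qquad z_c=p_{ab}v_c.$$
Then $z_s+z_t=z_{s+t}$ for $s,t\in G$. The new columns are $(v_1,0)$, $(v_2,0)$ and $(z_s,1)$ for $s\in G$. Their minors are monomials in the old minors, and the linear map is
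$$\theta(u)_{12s}=u_{12},\qquad \theta(u)_{ist}=u_{ig}+u_{g'g''},\qquad \theta(u)_{rst}=u_{ab}+u_{ac}+u_{bc}.$$
Here $i\in\{1,2\}$, the elements $r,s,t\in G$ are distinct, $g=s+t$, and $\{g,g',g''\}=\{a,b,c\}$.

\smallskip
All five constructions exist in characteristic $2$. Therefore every composition of these linear maps is admissible.

\begin{example}\label{ex:eta}
Let $|P|=5$ and $e\in P$. Apply the nucleus map to $P\setminus e$, with $e$ in the role of $\infty$, and then apply duality. This gives a map $\eta_e\colon V(2,P\setminus e)\to V(2,P)$. Evaluating the five maps $\rho_O$ shows that
$$\eta_e(e_{xy})=e_{xy}+e_{zw}\qquad\text{for } P\setminus e=\{x,y,z,w\}.$$
On trees, $\eta_e$ doubles the length of the internal edge and attaches the leaf $e$ at its midpoint.
\end{example}

\begin{example}\label{ex:contractions}
For $w\in V(3,F)$ and $s\in F$, let $w/s\in V(2,F\setminus s)$ be the minor $(w_{sij})_{ij}$. The following identities are read off from the formulas above.

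We have $\nu(u)/\infty=2u$. For $s\neq\infty$, the vector $\nu(u)/s$ equals $u$, with the label $s$ replaced by $\infty$.

For $s\in G$, the vector $\theta(u)/s$ equals $u$, with each label $g\in\{a,b,c\}$ replaced by $s+g$. The vector $\theta(u)/1$ is obtained by deleting $2$ from $u$, renaming $1$ as $0$, and applying $\eta_2$. The same holds with $1$ and $2$ interchanged.
\end{example}

\section{Octahedra and pentads}\label{sec:octahedra}

We begin with targets on four and five elements. The first lemma is a tropical form of Feler's description of the functions omitting two values \cite{Feler}.

\begin{lemma}\label{lem:four}
Let $T\colon V(k,E)\to V(l,F)$ be admissible and let $O'$ be an octahedron of the target. Then either $\rho_{O'}\circ T=0$, or
$$\rho_{O'}\circ T=\lambda\rho_O$$
for some $\lambda>0$, some octahedron $O$, and some bijection between the pairings of $O'$ and those of $O$.
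\end{lemma}

\begin{proof}
Put $A=\rho_{O'}\circ T$ and assume $A\ne0$. Write $e_1,e_2,e_3$ for the generators of the rays of $\Lambda$. Let $X_j$ be the class of all $B$ such that $A(e_B)=c_Be_j$ with $c_B>0$. The sum of two non-zero vectors on different rays is not in $\Lambda$. Hence members of different classes are adjacent.

The map $A$ kills $\sum_{B\ni i}e_B$ for every $i$, and the only relation among $e_1,e_2,e_3$ is that their sum vanishes. Therefore the vector
$$x=\sum_{B\in X_j}c_B\mathbf 1_B\in\R^E$$
does not depend on $j$, where $\mathbf 1_B$ is the indicator vector of $B$. In particular all three classes are non-empty.

The indicator vectors of pairwise adjacent sets are linearly independent, since their Gram matrix has diagonal entries $k$ and all other entries $k-1$. So at most one class consists of pairwise adjacent sets. We may assume that $X_1$ contains a distant pair $B_1,B_1'$ and $X_2$ contains a distant pair $B_2,B_2'$. Then $B_1,B_1'$ are antipodal in an octahedron $O$ whose vertices include $X_2\cup X_3$. Thus $B_2,B_2'$ are antipodal in $O$, and the vertices of $O$ include $X_1$ as well. The class $X_3$ contains one of the two remaining vertices. The other is distant from it, so it is not in $X_1\cup X_2$.

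Hence each class lies in its own antipodal pair of $O$. It follows that $x$ is constant on both blocks of each pairing, and so $x$ has a constant value $\lambda$ on the quartet. This means that all six vertices lie in a class and have $c_B=\lambda$.
\end{proof}

In the second case we say that $O'$ is \emph{live}. We call $f(O')=O$ its \emph{source}, $\lambda$ its \emph{scale}, and the bijection of pairings its \emph{matching}. By Lemma \ref{lem:injective}, these data determine $T$.

\begin{prop}\label{prop:five}
Let $|P|=5$ and let $T\colon V(k,E)\to V(2,P)$ be admissible and non-zero. Then one of the following holds, for some $\lambda>0$:
\begin{enumerate}
\item $T=\lambda\mu$, where $\mu$ is a minor map or a dual minor map.
\item $T=\lambda\,\eta_e\circ\mu$, where $e\in P$ and $\mu$ is a minor map to $V(2,P\setminus e)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $x\in P$, write $\rho_x$ for the map of the octahedron with quartet $P\setminus x$. If it is live, let $O_x$ and $\lambda_x$ be its source and scale. A non-zero point of $\Dr(2,P)$ has the form $se_{ab}$ or $se_{ab}+te_{cd}$, where $P=\{a,b,c,d,e\}$ and $s,t>0$. The first is killed by exactly $\rho_a$ and $\rho_b$. The second is killed by no $\rho_x$.

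\emph{Case 1: the sources of the live octahedra are distinct.} Let $x$ be live. For every vertex $B$ of $O_x$ we have $T(e_B)\ne0$, so $B$ is a vertex of at least two other sources. This gives at least $12$ incidences. On the other hand $O_x$ shares at most three vertices with each of at most four other sources. Hence equality holds throughout. All five octahedra are live, any two sources share three vertices, and each of their vertices lies in exactly three sources.

For such a vertex $B$ we get $T(e_B)=se_{ab}$, where $s=\lambda_z$ for the three elements $z\ne a,b$. So all scales are equal to some $\lambda$. The three common vertices of $O_x$ and $O_y$ include no antipodal pair, so they correspond to the three different pairs in $P\setminus\{x,y\}$. Therefore each pair $ab$ corresponds to exactly one set $B_{ab}$, and $T(e_B)=0$ for all other $B$. The sets $B_{ab}$ and $B_{cd}$ are antipodal in $O_e$.

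Write $P=\{1,\dots,5\}$. The vertices $B_{12},B_{13},B_{23}$ of $O_5$ are pairwise adjacent, so they have $k-2$ or $k-1$ elements in common. Passing to complements in $E$ interchanges the two possibilities, and it interchanges minor maps with dual minor maps. So we may assume that the intersection is a $(k-2)$-set $S$. Then $B_{ij}=S\cup\{\iota(i),\iota(j)\}$ for $i,j\le3$ and suitable $\iota(1),\iota(2),\iota(3)\in E$. Both $O_5$ and $O_4$ contain these three vertices. Let $\iota(4)$ and $\iota(5)$ be the fourth elements of their respective quartets. They differ because $O_4\ne O_5$. Taking antipodes gives the same formula for $B_{i4}$ and $B_{i5}$ with $i\le3$. Finally $O_3$ is determined by its antipodal vertices $B_{14},B_{25}$, which gives the formula for $B_{45}$. Thus (1) holds.

\emph{Case 2: $O_x=O_y=O$ for some $x\ne y$.} If $B$ is not a vertex of $O$, then $T(e_B)$ is a non-negative multiple of $e_{xy}$. A source $O_z\ne O$ would have at least three such vertices, and $\rho_z\circ T$ would send them to a single ray. This is impossible, so all sources equal $O$.

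By Lemma \ref{lem:injective}, the map $T$ factors through $\rho_O$. Let $t_1,t_2,t_3\in\Dr(2,P)$ be the images of the three generators of $\Lambda$. For live $z$, the vectors $\rho_z(t_i)$ have length $\lambda_z$ and lie on three different rays. For other $z$ they vanish. If $t_1=se_{ab}$, then these lengths force $t_2=t_1$, a contradiction. Hence $t_1=se_{ab}+te_{cd}$, and
$$\lambda_a=\lambda_b=t,\qquad\lambda_c=\lambda_d=s,\qquad\lambda_e=s+t.$$
The largest scale singles out $e$. So $t_2$ and $t_3$ have the same form for the other two pairings of $P\setminus e$. This forces $s=t$. Every bijection between the pairings of two quartets comes from a bijection of the quartets, so (2) holds.
\end{proof}

Now let $T\colon V(k,E)\to V(l,F)$ be admissible and non-zero, with $m=|F|\ge5$. A \emph{pentad} is a family of five octahedra of one of the following two kinds, where $P$ is a $5$-set disjoint from $S$:
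$$\{(S,P\setminus x)\}_{x\in P}\quad\text{(\emph{primal})},\qquad\qquad\{(S\cup x,P\setminus x)\}_{x\in P}\quad\text{(\emph{dual})}.$$
In both cases we say that the octahedron indexed by $x$ \emph{omits} $x$. Two distinct octahedra lie in at most one pentad. A pentad of the target defines a minor map or dual minor map $V(l,F)\to V(2,P)$. It identifies the five octahedra, together with their pairings, with those of $V(2,P)$. We can apply Proposition \ref{prop:five} to its composition with $T$.

If one octahedron of a pentad is live, then all five are. Within pentads we can exchange an element of a quartet with any element outside it, so any two octahedra are joined by a chain of pentads. Hence \emph{all octahedra of the target are live}. We call a pentad \emph{regular} or \emph{special} according to whether (1) or (2) holds.

\begin{itemize}
\item In a regular pentad the scales are equal, and the sources are the five distinct members of a pentad. There is a labeling $\iota\colon P\to E$ such that the source of the octahedron omitting $x$ has quartet $\iota(P\setminus x)$. The matchings are induced by $\iota$.
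\item In a special pentad the sources are equal. Four octahedra have the same scale $\lambda$ and are called \emph{light}. The fifth, which omits $e$, has scale $2\lambda$ and is called \emph{heavy}. Consider a pairing of the light octahedron omitting $x$, and the pairing of the heavy octahedron obtained from it by replacing $e$ by $x$. These two are matched with the same pairing of the source.
\end{itemize}

\section{Maps with regular pentads}\label{sec:regular}

A matching determines a bijection of quartets only up to the Klein four-group. So we have to prove that the labelings of different regular pentads fit together. If two sets of the same size differ in one element, we call the bijection between them which fixes their intersection \emph{natural}. For two octahedra of a regular pentad, the natural bijection between their quartets and the natural bijection between their source quartets induce the same map on pairings, under the matchings.

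\begin{lemma}\label{lem:six}
Let $|F|=6$ and let $T\colon V(k,E)\to V(2,F)$ be admissible and non-zero. Then all six pentads are regular, and any two of their labelings agree where both are defined.
\end{lemma}

\begin{proof}
We denote the pentad on $F\setminus x$ by $x$, and the octahedron on $F\setminus\{x,y\}$ by $xy$. Suppose that $x$ is special and $y$ is regular. For any other $z$ we have $f(yz)\ne f(xy)=f(xz)$, so $z$ is regular. Hence $xy$, $yz$ and $xz$ have the same scale. Then all scales in the pentad $x$ are equal, which is false.

Suppose that all pentads are special. Then all octahedra have the same source $O$. If $B$ is a vertex of $O$, then $T(e_B)$ is a trivalent tree. Its restriction to any five leaves has two internal edges of equal length. If the tree had splits $ab|cdef$, $abc|def$, $abcd|ef$ of lengths $s_1,s_2,s_3$, then deleting $a$ and deleting $c$ would give $s_2=s_3=s_1+s_2$. So its splits are those of three disjoint pairs of leaves, and they have equal lengths. These pairs are the complements of the quartets of largest scale. Hence $T(e_B)$ does not depend on the vertex $B$, which contradicts Lemma \ref{lem:four}.

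So all pentads are regular. Let $\iota,\iota'$ be the labelings of $x,y$, and let $z\ne x,y$. The source quartets $Q_{xy},Q_{xz},Q_{yz}$ pairwise share exactly three elements, and
$$Q_{xy}\setminus Q_{xz}=\{\iota(z)\},\qquad Q_{xy}\setminus Q_{yz}=\{\iota'(z)\}.$$
If $\iota(z)\ne\iota'(z)$, then the three quartets lie in a common $5$-set. The natural bijections $Q_{xy}\to Q_{xz}\to Q_{yz}\to Q_{xy}$ then compose to a transposition, which acts non-trivially on pairings. But for the quartets of $xy$, $xz$, $yz$ in the target, the composition is the identity. Hence $\iota(z)=\iota'(z)$.
\end{proof}

Next let the target be $V(3,F)$ with $|F|=6$. We arrange its octahedra in a $6\times6$ array with empty diagonal. The \emph{entry} $(s,t)$ is the octahedron $(\{s\},F\setminus\{s,t\})$. The \emph{row} $s$ is the primal pentad on $F\setminus s$, in which this entry omits $t$. The \emph{column} $t$ is the dual pentad on $F\setminus t$, in which this entry omits $s$. The labeling of a regular row $s$ is denoted $\iota_s$.

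\begin{lemma}\label{lem:tworows}
Let $s,s'$ be distinct regular rows and put $R=F\setminus\{s,s'\}$.
\begin{enumerate}
\item If no column in $R$ is special, then $\iota_s=\iota_{s'}$ on $R$.
\item If exactly one column in $R$ is special, then $\iota_s(t)=\iota_{s'}(t)$ for the three regular $t\in R$, and $\iota_s(s')=\iota_{s'}(s)$.
\item If exactly two columns in $R$ are special, then $\iota_s$ and $\iota_{s'}$ agree on them. For the other two columns $t,t'$ we have $\iota_s(t)=\iota_{s'}(t')$. Moreover $\iota_s(s')=\iota_{s'}(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y,Y'$ be the images of $\iota_s,\iota_{s'}$ and put $x_t=\iota_s(t)$. Define a bijection $h\colon Y\to Y'$ by $h(x_t)=\iota_{s'}(t)$ for $t\in R$ and $h(\iota_s(s'))=\iota_{s'}(s)$. The source quartets of $(s,t)$ and $(s',t)$ are $Q_t=Y\setminus x_t$ and $Q_t'=Y'\setminus h(x_t)$. If $t$ is special, they are equal. If $t$ is regular, they share exactly three elements, and $h|_{Q_t}$ induces the same map on pairings as the natural bijection $Q_t\to Q'_t$. So these two bijections differ by the identity or by a double transposition of $Q_t$.

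If $|Y\cap Y'|\le3$, then $|Y\cap Y'|=3$ and all four elements $x_t$ lie outside $Y\cap Y'$. This is impossible.

Suppose that $|Y\cap Y'|=4$. For at least two $t\in R$, both $x_t$ and $h(x_t)$ lie in $Y\cap Y'$. Such a column $t$ is regular and satisfies $h(x_t)=x_t$. Apply the previous observation to one of these columns. A double transposition of $Q_t$ has no fixed point, so the second column shows that $h$ is the natural bijection $Y\to Y'$. Now a column $t$ is special if and only if $x_t\notin Y\cap Y'$. So at most one is special, and the conclusion of (1) or (2) holds accordingly.

Suppose that $Y=Y'$. Then $t$ is special if and only if $h$ fixes $x_t$. For regular $t$, the natural bijection is the restriction of the transposition of $x_t$ and $h(x_t)$. So removing $x_t$ from its cycle in $h$ gives the identity or a double transposition. In each of our three cases there is a regular $t\in R$. Hence $h$ is either a transposition, or the product of a $2$-cycle and a disjoint $3$-cycle which contains $x_t$ for every regular $t$. In the second case $h$ has no fixed point, so the $3$-cycle would contain all four $x_t$. Therefore $h$ is a transposition, and at least two columns in $R$ are special. If exactly two are, then $h$ exchanges $x_t$ and $x_{t'}$. This is the conclusion of (3).
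\end{proof}

\begin{thm}\label{thm:regular}
Let $T\colon V(k,E)\to V(l,F)$ be admissible and non-zero, with $m\ge5$ and $l\le m-l$. Assume that all pentads are regular. Then $T$ is a positive multiple of $\mu$ or, for $l\ge3$, of $\ver_l\circ\mu$, where $\mu$ is a minor map or a dual minor map.
\end{thm}

\begin{proof}
All scales are equal, and we may assume that they are $1$.

Fix $x\in F$ and consider the primal pentads, given by pairs $(S,P)$, with $x\in P$. Any two are joined by steps which exchange an element of $P\setminus x$ with an element outside $P$. Such a step does not change the label of $x$. If the new element lies outside $S$, this follows from Lemma \ref{lem:six}. If it lies in $S$, it follows from Lemma \ref{lem:tworows}~(1). In each case we apply the lemma to a six-element minor of the target. So the labelings of all primal pentads are restrictions of one map $\iota\colon F\to E$. It is injective, since any two elements lie in a common set $P$. We identify $F$ with $\iota(F)$. Since $m-l\ge3$, every octahedron lies in a primal pentad. Hence
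$$f(S,Q)=(\sigma(S,Q),Q)$$
for certain sets $\sigma(S,Q)\subset E$, and all matchings are the identity.

The sources of a pentad on $P$ form a primal or dual pentad on $P$. This has two consequences. First, $\sigma(O')\setminus P$ is the same for its five octahedra $O'$. Second, the set $\sigma(O')$ contains the element omitted by $O'$ either for all five or for none.

By the first property, $C=\sigma(S,Q)\setminus F$ is constant. Fix $y\in F$. The octahedra with $y\in S$ are joined by pentads with $y\notin P$. So either all or none of them satisfy $y\in\sigma(S,Q)$. By the second property, applied to dual pentads, the outcome is the same for every $y$. The same argument applies to the octahedra with $y\notin S\cup Q$, using primal pentads. Therefore one of the four formulas
$$\sigma(S,Q)=C\cup S,\qquad C\cup\big(F\setminus(S\cup Q)\big),\qquad C,\qquad C\cup(F\setminus Q)$$
holds for all octahedra. These are the sources of a minor map, of a dual minor map, of a minor map followed by $\ver_l$, and of a dual minor map followed by $\ver_l$. For $l=2$ the last two formulas repeat the first two. The claim follows from Lemma \ref{lem:injective}.
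\end{proof}

\section{Special pentads in rank $3$}\label{sec:rank3}

In this section we complete the classification of admissible maps. By Lemma \ref{lem:six}, a special primal pentad can only occur if $m-l=3$. Dually, a special dual pentad can only occur if $l=3$. In the next three propositions, $T\colon V(k,E)\to V(3,F)$ is admissible and non-zero.

\begin{prop}\label{prop:nucleus}
Let $m\ge6$. Assume that all primal pentads are regular and that some dual pentad is special. Then $T$ is a positive multiple of $\nu\circ\mu$, where $\mu$ is a minor map or a dual minor map.
\end{prop}

\begin{proof}
By Theorem \ref{thm:regular}, for each $s\in F$ we have $T(w)/s=\lambda_s\mu_s(w)$. Here $\mu_s$ is a minor map or dual minor map, with labeling $\iota_s$. The dual pentad on $P$ has the scales $\lambda_s$, for $s\in P$. So the numbers $\lambda_s$ are not all equal. Choose $s_0$ and an element $\infty\in F$ with $\lambda_{s_0}<\lambda_\infty$. Every dual pentad containing both is special. Hence $\lambda_\infty=2\lambda$ and $\lambda_s=\lambda$ for all $s\ne\infty$, for some $\lambda$. So all dual pentads containing $\infty$ are special. Consequently
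\begin{equation}\label{eq:nucleus}
f(\{s\},R\cup\infty)=f(\{\infty\},R\cup s)
\end{equation}
for all $s\neq\infty$ and all $3$-subsets $R$ of $F\setminus\{s,\infty\}$.

The sources $(S,Q)$ of a minor map to rank $2$ all have the same set $S$. Those of a dual minor map all have the same set $S\cup Q$. Two distinct sources determine which case occurs and what the common set is. So by \eqref{eq:nucleus}, the maps $\mu_s$ and $\mu_\infty$ differ only in their labelings. Moreover $\iota_s(R\cup\infty)=\iota_\infty(R\cup s)$ for all $R$. The set $F\setminus\{s,\infty\}$ has at least four elements. Intersecting over all $R$, and then over all $R$ containing a given element $x$, we get $\iota_s(\infty)=\iota_\infty(s)$ and $\iota_s(x)=\iota_\infty(x)$. By Example \ref{ex:contractions} and Lemma \ref{lem:injective}, we conclude that $T=\lambda\,\nu\circ\mu_\infty$.
\end{proof}

It remains to treat $m=6$. We use the array from Section \ref{sec:regular} and refer to its rows and columns as \emph{lines}. The row $s$ \emph{meets} the column $t$ if $s\ne t$.

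\begin{prop}\label{prop:diagonal}
Let $m=6$. Assume that some row and some column are special, but that not all lines are. Then, after relabeling $F$, the map $T$ is a positive multiple of $\theta\circ\mu$, where $\mu$ is a minor map or a dual minor map.
\end{prop}

\begin{proof}
Suppose that a special column meets two special rows. Then these rows have the same source. The four columns meeting both rows have a repeated source, so they are special with this source. Then every row, and hence every column, has a repeated source. This contradicts our hypothesis. By symmetry, each special line meets at most one special line.

In particular there are at least four regular rows and four regular columns. They are connected through their common entries, so they all have the same scale. A special line has at least four entries on regular lines. These are its light entries, and its heavy entry must lie on another special line. After relabeling, $F=\{1,\dots,6\}$ and the row $1$ and the column $2$ are special. The only other lines which can be special are the row $2$ and the column $1$.

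Suppose that the column $1$ is regular. Lemma \ref{lem:tworows}~(2), applied to the rows $3,4,5$, gives
$$\iota_3(4)=\iota_5(4)=\iota_4(5)=\iota_3(5).$$
This contradicts the injectivity of $\iota_3$. So the columns $1$ and $2$ are both special.

Identify $\{3,4,5,6\}$ with the Klein four-group $G$. The two distinct sources $f(s,1)$ and $f(s,2)$ do not depend on $s\in G$. Hence the sources of each row $s\in G$ form the same pentad. By Lemma \ref{lem:tworows}~(3), the labels $\iota_s(1)$ and $\iota_s(2)$ do not depend on $s\in G$, and for $t\in G\setminus s$ the label $\iota_s(t)$ depends only on $s+t$. By Example \ref{ex:contractions}, there are $\lambda>0$ and a minor map or dual minor map $\mu$ such that $T$ and $\lambda\,\theta\circ\mu$ agree on all entries in these four rows.

Every column contains at least three such entries. In $V(2,P)$ with $|P|=5$, the common kernel of $\rho_x$ and $\rho_y$ is spanned by $e_{xy}$, which no third $\rho_z$ kills. So three entries of a column determine the other two. Hence $T=\lambda\,\theta\circ\mu$.
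\end{proof}

\begin{prop}\label{prop:allspecial}
Let $m=6$ and assume that all lines are special. Then, after relabeling $F$, the map $T$ is a positive multiple of $\theta\circ\eta_a\circ\mu$ or of $\theta\circ\eta_2\circ\mu$, where $\mu$ is a minor map.
\end{prop}

\begin{proof}
All entries have the same source $O$. The \emph{pattern} of $T$ records the position of the heavy entry in each line. In a special pentad, this position together with the scale and matching of one entry determines the scales and matchings of all five. So $O$ and the pattern determine $T$ up to a positive scalar and a relabeling of the quartet of $O$. We show that only two patterns are possible, up to relabeling $F$.

Define the \emph{level} of a line as the scale of its light entries. If two lines of equal level meet, their common entry is heavy in both or in neither. If their levels differ, the entry is heavy in the lower line and light in the higher line, and the levels differ by a factor $2$. In particular, a line meets at most one line of higher level.

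\emph{Case 1: the levels are not all equal.} If two rows had maximal level, so would the four columns meeting both, and then so would all lines. Hence at most one row, and likewise at most one column, has maximal level. The heavy entry of a line of maximal level lies on a second such line. So we may assume that the lines of maximal level are the row $1$ and the column $2$, and that $(1,2)$ is heavy in both.

For $s\ge3$, the row $s$ and the column $s$ have half the maximal level, and their heavy entries are $(s,2)$ and $(1,s)$. The row $2$ meets four of these columns, so its level is not lower than theirs. As it is not maximal, it is equal to theirs. Its entries in these four columns are therefore light, and its heavy entry is $(2,1)$. The same argument applies to the column $1$. So the pattern is unique.

\emph{Case 2: all levels are equal.} The heavy entries are $(s,\tau(s))$ for a permutation $\tau$ of $F$ without fixed points. We claim that $\tau$ is an involution, so that the pattern is again unique.

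Otherwise there are distinct $s',s,t$ with $\tau(s')=s$ and $\tau(s)=t$. Choose $t'\notin\{s',s,t,\tau(t)\}$. Put $x=\tau^{-1}(t')$, which is different from $s',s,t,t'$, and let $y$ be the sixth element of $F$. Write $\sim$ for pairings which are matched with the same pairing of $O$. The row $s$, the column $t$ and the row $s'$ give, in this order,
$$xy|s't\ \text{in }(s,t')\ \sim\ xy|s't'\ \text{in }(s,t)\ \sim\ xy|st'\ \text{in }(s',t)\ \sim\ xy|st\ \text{in }(s',t').$$
The heavy entry of the column $t'$ omits $x$. In that entry, the first pairing above corresponds to $sy|s't$ and the last one corresponds to $s'y|st$. These are different, which is a contradiction.

Finally, the maps $\theta\circ\eta_2$ and $\theta\circ\eta_a$ are admissible and non-zero. Each has only one source, so all its lines are special. By Example \ref{ex:contractions}, the first has rows of different levels, and the second has all rows of level $1$. So they realize the two patterns.
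\end{proof}

\begin{thm}\label{thm:linear}
For a non-zero linear map $T\colon V(k,E)\to V(l,F)$ the following are equivalent:
\begin{enumerate}
\item $T(\Dr(k,E))\subset\Dr(l,F)$.
\item $T(\TGr_K(k,E))\subset\Dr(l,F)$ for some algebraically closed field $K$.
\item Up to relabeling $F$ and composing with duality on the target, $T=\lambda\,\gamma\circ\mu$. Here $\lambda>0$, the map $\mu$ is a minor map or a dual minor map, and $\gamma$ is one of
$$\mathrm{id},\qquad \ver_l\ \ (3\le l\le m-3),\qquad\nu,\qquad\theta,\qquad\theta\circ\eta_a,\qquad\theta\circ\eta_2.$$
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2), and (2) implies that $T$ is admissible by Lemma \ref{lem:test}. An admissible map satisfies (1) by Lemma \ref{lem:four}. We saw in Section \ref{sec:examples} that the maps in (3) are admissible.

It remains to show that an admissible $T$ satisfies (3). After composing with duality we may assume $l\le m-l$. For $m=4$ we apply Lemma \ref{lem:four}. For $m=5$ we apply Proposition \ref{prop:five} and Example \ref{ex:eta}. Let $m\ge6$. If all pentads are regular, we apply Theorem \ref{thm:regular}. Otherwise $l=3$, by Lemma \ref{lem:six} and its dual. If all primal pentads are regular, which is automatic for $m\ge7$, we apply Proposition \ref{prop:nucleus}. If $m=6$ and all dual pentads are regular, we apply the same proposition after composing with duality. The remaining cases are Propositions \ref{prop:diagonal} and \ref{prop:allspecial}.
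\end{proof}

\begin{cor}\label{cor:aut}
A surjective linear map as in Theorem \ref{thm:linear} is a positive multiple of a minor map or of a dual minor map. The linear automorphisms of $V(k,E)$ which preserve $\Dr(k,E)$ are the positive multiples of the permutations of $E$, possibly composed with duality if $n=2k$. The same holds for $\TGr_K(k,E)$.
\end{cor}

\begin{proof}
If $\gamma\ne\mathrm{id}$, then two distinct octahedra $O',O''$ of the target have the same source. So $\rho_{O'}\circ T$ and $\rho_{O''}\circ T$ have the same kernel. As $\rho_{O'}$ and $\rho_{O''}$ have different kernels, $T$ is not surjective. A minor map or dual minor map whose labeling is not onto $E$ kills some $e_B$, so it is not injective. Conversely, permutations and duality come from isomorphisms of configuration spaces and preserve both fans.
\end{proof}

\section{Morphisms of configuration spaces}\label{sec:morphisms}

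In characteristic $p>0$, the \emph{Frobenius map} of $X(l,F)$ is the $K$-morphism which raises all matrix entries to the $p$-th power. Its linear map is multiplication by $p$.

\begin{thm}\label{thm:morphisms}
Let $K$ be algebraically closed of characteristic $p\ge0$. Every non-constant morphism $\phi\colon X(k,E)\to X(l,F)$ is a composition of minor maps, Gale dualities and Veronese maps, of Frobenius maps if $p>0$, and of nucleus maps and diagonal maps if $p=2$.

More precisely, up to relabeling $F$, duality on the target and a power of Frobenius, $\phi$ is the morphism corresponding to one of the maps $\gamma\circ\mu$ in Theorem \ref{thm:linear}. If $p\ne2$, then $\gamma$ is the identity or a Veronese map.
\end{thm}

\begin{proof}
The map $T=\trop(\phi)$ is admissible. By Lemma \ref{lem:injective}, some cross ratio pulls back to a non-constant unit, so $T\ne0$. Hence every octahedron $O'$ of the target is live. Let $\lambda$ be its scale, let $x'$ be one of its cross ratios, and let $x$ be the cross ratio of $f(O')$ which corresponds to $x'$ under the matching. By \eqref{eq:cross} and Lemma \ref{lem:four}, the number $\lambda$ is a positive integer and
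$$\phi^*x'=c\,x^\lambda,\qquad\phi^*(1-x')=c'(1-x)^\lambda$$
with $c,c'\in K^*$. Since $x$ is not constant, $cx^\lambda+c'(1-x)^\lambda=1$ is an identity of polynomials. Setting $x=0$ and $x=1$ gives $c=c'=1$. Write $\lambda=qr$, where $q$ is a power of $p$ and $p\nmid r$, with $q=1$ if $p=0$. Then $x^r+(1-x)^r=1$, and differentiating at $x=0$ shows that $r=1$.

Thus every scale is $1$ if $p=0$, and is a power of $p$ if $p>0$. Moreover $\phi^*x'=x^\lambda$. So by Lemma \ref{lem:injective}, a non-constant morphism is determined by its linear map.

By Theorem \ref{thm:linear} we may assume $T=\lambda\,\gamma\circ\mu$. Each map $\gamma$ in the list has an octahedron of scale $1$. Hence this $\lambda$ is $1$ or a power of $p$. If $\gamma$ is neither the identity nor a Veronese map, then it has a special pentad. In that case two scales have ratio $2$, which forces $p=2$. So $\gamma\circ\mu$ is always the linear map of a morphism $\phi_0$ over $K$, composed of the constructions of Section \ref{sec:examples}. The composition of $\phi_0$ with the appropriate power of Frobenius has linear map $T$. Therefore it equals $\phi$.
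\end{proof}

Let $Y(k,n)\subset(\PP^{k-1}_\C)^n$ be the space of ordered configurations in linear general position, before dividing by projective equivalence. Using the first $k+1$ points as a projective frame, we get $Y(k,n)\cong\PGL_k(\C)\times X(k,n)$.

\begin{cor}\label{cor:holomorphic}
Every non-constant holomorphic map $X(k,n)\to X(l,m)$ is a composition of minor maps, Gale dualities and Veronese maps. Every holomorphic map $Y(k,n)\to Y(l,m)$ descends to a holomorphic map $X(k,n)\to X(l,m)$. In particular, for $m>n$ its image lies in a single $\PGL_l(\C)$-orbit, and the forgetful map $Y(k,n+1)\to Y(k,n)$ has no holomorphic section.
\end{cor}

\begin{proof}
Every cross ratio takes values in $\PP^1\setminus\{0,1,\infty\}$, which is the quotient of the upper half-plane by a torsion-free arithmetic group. By Borel's extension theorem \cite{Borel}, a holomorphic map from a smooth complex algebraic variety to such a quotient is algebraic. So by Lemma \ref{lem:injective}, every holomorphic map $X(k,n)\to X(l,m)$ is a morphism, and Theorem \ref{thm:morphisms} applies.

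Now consider a holomorphic map $Y(k,n)\to Y(l,m)$. By Picard's theorem, the pullback of a cross ratio is constant on the orbits of every one-parameter subgroup $\C\to\PGL_k(\C)$. These subgroups generate $\PGL_k(\C)$, so the map descends. The last assertions follow because minor maps, dualities and Veronese maps do not increase the number of points.
\end{proof}

\end{document}
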